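\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{known}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\def\R{\mathbf R}\def\C{\mathbf C}\def\Q{\mathbf Q}\def\Z{\mathbf Z}
\def\T{\mathbf T}\def\GG{\mathbf G}\def\E{\mathbb E}\def\D{\mathbb D}
\def\cG{\mathcal G}\def\cM{\mathcal M}\def\cP{\mathcal P}
\def\cK{\mathcal K}\def\cZ{\mathcal Z}\def\cA{\mathcal A}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{\textbf{Uniform Stability of Higher Rank Lattices\\ beyond Finite Dimensions}}
\author{Claude}
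\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Glebsky, Lubotzky, Monod and Rangarajan proved that finite-dimensional unitary almost representations of many higher rank lattices are uniformly close to representations. In infinite dimensions this is false for the operator norm. We show that it is true for every Schatten $p$-norm with $p<\infty$, and indeed for every unitarily invariant norm not equivalent to the operator norm. This holds for every lattice in a simply connected simple algebraic group of rank at least two over a local field. For semisimple groups, we prove that the corresponding statement holds in all semifinite von Neumann algebras if and only if no simple factor has rank one or is of Hermitian type.
\end{abstract}

\section*{Introduction}
Throughout, $G=\prod_i\GG_i(K_i)$ is a finite product, where $K_i$ is a local field and $\GG_i$ is a connected, simply connected, almost $K_i$-simple, isotropic group. We let $\Gamma$ be a lattice in $G$, not necessarily irreducible. A factor is \emph{Hermitian} if it is a real Lie group whose symmetric space is Hermitian. We ask whether a map from $\Gamma$ to a unitary group that is uniformly almost multiplicative must be uniformly close to a representation.

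\subsection*{Uniform Stability and the Dimension}
The \emph{defect} of a unitary valued map $\phi$ in a norm $\|\cdot\|$ is
\[\df(\phi)=\sup_{\gamma,\delta\in\Gamma}\|\phi(\gamma)\phi(\delta)-\phi(\gamma\delta)\|.\]
The group is \emph{uniformly stable with a linear estimate} if there are $C,\epsilon_0>0$ such that every $\phi$ of defect less than $\epsilon_0$ is within uniform distance $C\df(\phi)$ of a representation on the same space.

Kazhdan \cite{Kaz} proved this for amenable groups and the operator norm, on any Hilbert space. Burger, Ozawa and Thom \cite{BOT} obtained finite-dimensional stability for $SL_n(\Z)$, $n\ge3$. They also showed that infinite-dimensional stability in the operator norm fails for every group containing a non-abelian free group. By the recent preprint \cite{OAI}, it characterizes amenability. The closest earlier result is the following.

\begin{known}[\cite{GLMR}]
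If $G$ has Property-$G(\mathcal Q_1,\mathcal Q_2)$, then $\Gamma$ is uniformly stable with a linear estimate with respect to the groups $U(n)$, $n<\infty$, with submultiplicative unitarily invariant norms.
\end{known}

The hypothesis concerns the bounded cohomology of two parabolic subgroups. It forces each simple factor to be non-Hermitian of rank at least two, and it also fails for groups such as $SL_3(\R)$.

\section*{Main Results and Methods}
Our purpose is to remove the restriction to finite dimensions, and to do so for a larger class of lattices. Hilbert spaces are separable. A unitarily invariant norm on finite rank operators is normalized to be $1$ on rank one projections. It is extended to all bounded operators, with values in $[0,\infty]$, by taking the supremum over finite rank compressions.

\begin{main}\label{A}
Let $G$ be simple of rank at least two. Then every lattice in $G$ is uniformly stable with a linear estimate on every Hilbert space, for every unitarily invariant norm not equivalent to the operator norm. On finite-dimensional spaces all unitarily invariant norms are allowed. The constants depend only on the lattice.
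\end{main}

By \cite{BOT}, the condition on the norm cannot be weakened.

To state the general results, let $M$ be a von Neumann algebra with separable predual and a faithful normal semifinite trace $\tau$. We regard $M$ as a corner of $M_\infty=M\bar\otimes B(\ell^2)$, with unit $1_M$. An \emph{invariant norm} is a seminorm $M_\infty\to[0,\infty]$ with $\sigma$-weakly closed balls such that $\|avb\|\le\|a\|_{op}\|v\|\|b\|_{op}$. Examples are the operator norm, the $L^p(\tau)$-norms and the Ky Fan norms
\[\|v\|_{(s)}=\sup\{|\tau(vb)|:\|b\|_{op}\le1,\ \|b\|_1\le s\}.\]
An operator $v$ is \emph{compact} if $\|v\|_{(s)}=o(s)$ as $s\to\infty$. Equivalently, the spectral projections of $|v|$ away from $0$ have finite trace. A map $\phi:\Gamma\to U(M)$ has \emph{uniformly compact defect} if its defect in $\|\cdot\|_{(s)}$ is $o(s)$. This is automatic if $\tau(1_M)<\infty$, or if the $L^p$-defect is finite for some $p<\infty$. A \emph{corner representation} is a homomorphism to $U(eM_\infty e)$ for some projection $e$.

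\begin{definition}
The group $\Gamma$ is \textbf{$C$-stable in $(M,\tau)$} if for every $\phi:\Gamma\to U(M)$ with uniformly compact defect there is one corner representation $\pi$ such that, for every invariant norm,
\[\sup_{\gamma\in\Gamma}\|\phi(\gamma)-\pi(\gamma)\|\le C\df(\phi).\]
\end{definition}

If the defect is small in the operator norm, $\pi$ can be taken with values in $U(M)$ (Lemma \ref{nocorner}).

\begin{main}\label{B}
The following are equivalent.
\begin{enumerate}
\item There is $C$ such that $\Gamma$ is $C$-stable in every $(M,\tau)$.
\item Every simple factor of $G$ is non-Hermitian of rank at least two.
\end{enumerate}
In this case $C$ can be chosen to depend only on $G$.
\end{main}

Matrix algebras give back the stability theorem of \cite{GLMR}. Theorem \ref{B} also gives operator norm stability in all $\mathrm{II}_1$ factors.

In $B(H)$, Hermitian factors can be allowed. Call an irreducible lattice \emph{exceptional} if it is cocompact, has absolute type $A_n$, $D_4$ or $E_6$, and its ambient group has both a Hermitian factor and a non-Hermitian archimedean factor.

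\begin{main}\label{Cthm}
Suppose that every simple factor of $G$ has rank at least two.
\begin{enumerate}
\item If no irreducible factor of $\Gamma$ is exceptional, there is $C$ such that $\Gamma$ is $C$-stable in $B(H)$ for every Hilbert space $H$.
\item Without exception, $\Gamma$ is uniformly stable with a linear estimate on every Hilbert space for the Schatten $p$-norms with $1\le p\le4$.
\end{enumerate}
\end{main}

Part (1) includes uniform flexible stability for the normalized Hilbert--Schmidt norm, which was left open in \cite[\S7]{GLMR}. We do not prove part (1) for exceptional lattices.

The proof does not use asymptotic cohomology. It has three steps.
\begin{itemize}
\item \textbf{Correction.} As in \cite{GLMR}, we induce $\phi$ to $G$ and correct it on amenable subgroups. For the correction we adapt the dilation method of De Chiffre, Ozawa and Thom \cite{DOT}, which extends a theorem of Gowers and Hatami \cite{GH}.
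\item \textbf{Gluing.} Contraction by a split torus shows that the corrections on two opposite unipotent subgroups generate an exact central extension of $G$. Singular elements of the torus play the same role as in \cite{MS,GLMR}. The algebra goes back to Steinberg \cite{St}, and has been used for cocycle rigidity by Damjanovi\'c and Katok \cite{DK}.
\item \textbf{Removing the multiplier.} This is easy without Hermitian factors. With them it needs a form of Deligne's theorem \cite{Del}, whose relevance to pointwise stability was found in \cite{DGLT,BLSW}. Where we cannot appeal to the congruence subgroup property, we use families of abelian varieties like those of Moret-Bailly \cite{MB}.
\end{itemize}

\subsection*{Outline of the Paper}
Norms, induction and contraction are set up in \S\ref{s1}, and the correction is carried out in \S\ref{s2}. In \S\ref{s3} we glue the corrections and prove Theorem \ref{B}. Hermitian factors are treated in \S\ref{s4}, which ends with the proofs of Theorems \ref{Cthm} and \ref{A}. The remaining cases are discussed in \S\ref{s5}.

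\section{Preliminaries and Basic Constructions}\label{s1}
We fix $(M,\tau)$ and a map $\phi:\Gamma\to U(M)$ with uniformly compact defect. In this section we reduce to a single norm, induce $\phi$ to $G$, and introduce the topology in which contraction will be used.

\subsection{Invariant Norms}
Every invariant norm satisfies $\|v\|=\|v^*\|=\||v|\|$, is monotone on positive operators, and satisfies
\begin{equation}\label{CS}
\|a^*b\|\le\tfrac12(\|a^*a\|+\|b^*b\|);
\end{equation}
see \cite[\S2]{DOT}. If $e$ is a projection and $v=ve$ is a contraction with polar decomposition $w|v|$, then $w-v=w(e-|v|)$. Hence
\begin{equation}\label{polar}
\|w-v\|\le\|e-v^*v\|.
\end{equation}

\begin{lemma}\label{nocorner}
Suppose $\Gamma$ is $C$-stable in $(M,\tau)$ and the operator norm defect of $\phi$ is less than $1/(C+1)$. Then $\pi$ can be taken with values in $U(M)$, with constant $5C+4$.
\end{lemma}
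\begin{proof}
Put $e=\pi(1)$. Since $\|\phi(1)-1_M\|\le\df(\phi)$, we have $\|e-1_M\|\le(C+1)\df(\phi)$ in every invariant norm. In particular $\|e-1_M\|_{op}<1$, so the polar part $w$ of $e1_M$ has $w^*w=1_M$ and $ww^*=e$. By \eqref{polar}, $\|w-1_M\|\le2\|e-1_M\|$. Replace $\pi$ by $w^*\pi w$.
\end{proof}

Take the $\sigma$-weakly closed convex hull of the operators $a(\phi(\gamma)\phi(\delta)-\phi(\gamma\delta))b$, with $a,b$ contractions. Its Minkowski functional $\|\cdot\|_\phi$ is an invariant norm in which $\phi$ has defect at most $1$. If $\|v\|_\phi\le C$, then $\|v\|\le C\df(\phi)$ for every invariant norm, and in particular $v$ is compact. So it suffices to prove our estimates for $\|\cdot\|_\phi$. We write $v\approx v'$ if $\|v-v'\|_\phi$ is bounded by a constant depending only on $G$.

\subsection{Induction and Contraction}
Let $X=\Gamma\backslash G$, with its invariant probability measure. Let $M$ act on $H$, and put $\cM=L^\infty(X)\bar\otimes M_\infty$. Denote by $\lambda(g)$ right translation on $L^2(X,H\otimes\ell^2)$. An \emph{operator over $g$} is one of the form $T=v\lambda(g)$ with $v\in\cM$. We regard $g$ as part of the data and write $T(x)=v(x)$. Thus $(TT')(x)=T(x)T'(xg)$.

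Put $\|T\|_\phi=\operatorname{ess\,sup}_x\|T(x)\|_\phi$, and use $\approx$ accordingly for operators over the same element. A ball of $\|\cdot\|_\phi$ in $M_\infty$ is cut out by countably many normal functionals. So the balls in $\cM$ are $\sigma$-weakly closed and convex, and estimates survive averaging by means.

Choose a Borel map $\ell:G\to\Gamma$ with $\ell(\gamma x)=\gamma\ell(x)$. Define $\hat\phi(g)$ over $g$ by
\[\hat\phi(g)(x)=\phi\big(\ell(x)^{-1}\ell(xg)\big).\]
It is a unitary of $L^2(X,H)$, and $\hat\phi(g)\hat\phi(h)\approx\hat\phi(gh)$.

A \emph{correction on} a closed subgroup $R\le G$ is a continuous unitary representation $\rho$ of $R$ on the range of a projection $e=\rho(1)\in\cM$, such that $\rho(r)$ lies over $r$ and $\rho(r)\approx\hat\phi(r)$ for all $r\in R$.

Let $\mathcal S$ be the set of contractions in $M_\infty$ that differ from some $\phi(\gamma)$ by a compact operator. It is closed under products and adjoints. It is separable for $\|\cdot\|_{(1)}$, since compact operators are approximated in this norm by elements of $L^1(\tau)$. Let $\cP$ be the set of operators $T$, over any element of $G$, with $T(x)\in\mathcal S$ almost everywhere. Put
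\[d(T,T')=\int_X\|T(x)-T'(x)\|_{(1)}\,dx.\]
We say that $T_j\to T$ in $\cP$ if the underlying elements of $G$ converge and $d(T_j,T)\to0$. This topology is second countable. Products and adjoints are continuous, because translation is continuous on $L^1$-functions with values in a separable normed space.

Every correction $\rho$ takes values in $\cP$ and is continuous there. Indeed, $r\mapsto d(\rho(r),T)$ is lower semicontinuous for each $T$, so $\rho$ is Borel. A Borel homomorphism from $R$ to a second countable topological group is continuous, by Pettis's theorem.

Given a correction $\rho$ on $R$, say that $a\in R$ \emph{contracts} $T=eTe\in\cP$ if $\rho(a^j)T\rho(a^{-j})\to e$ in $\cP$ as $j\to\infty$. If $u\in R$ and $a^jua^{-j}\to1$, then $a$ contracts $\rho(u)$.

\begin{lemma}\label{mautner}
Suppose that $a$ contracts $T$.
\begin{enumerate}
\item If $a$ contracts $T'$, and $T,T'$ lie over the same element, then $T=T'$.
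\item If $f=efe\in\cP$ lies over $1$ and commutes with $\rho(a)$, then $f$ commutes with $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $T_j=\rho(a^j)T\rho(a^{-j})$. For two operators on the range of $e$ lying over the same element, $d$ is invariant under conjugation by $\rho(a)$. Thus $d(T,T')=d(T_j,T'_j)\to0$ and $d(Tf,fT)=d(T_jf,fT_j)\to0$.
\end{proof}

\subsection{Root Groups}\label{roots}
Fix a maximal split torus in each factor, and let $N$ be the normalizer of their product. Let $\Phi$ be the set of indivisible relative roots. Denote by $U_\alpha$ the root groups, with $U_{2\alpha}\subseteq U_\alpha$, and by $U^\pm$ the groups generated by the positive and negative ones. For $1\ne u\in U_\alpha$ there are $u',u''\in U_{-\alpha}$ such that $m(u)=u'uu''$ lies in $N$ and induces the reflection $s_\alpha$. Also $N\cap U^+=1$. See \cite[\S6.1]{BT}.

Evaluating the cocharacters of each torus at a fixed $\varpi_i\in K_i$ with $0<|\varpi_i|<1$ gives a discrete free abelian group $A$, normalized by $N$. An element $a\in A$ contracts $U_\alpha$ if $\langle\alpha,a\rangle>0$ and centralizes it if $\langle\alpha,a\rangle=0$. The groups $AU^\pm$ are closed and solvable.

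Every element of $G$ is a product of boundedly many elements of $U^+\cup U^-$; see the proof of \cite[Proposition 6.1.1]{GLMR}. Each $u\in U^\pm$ is a commutator: if $a$ contracts $U^\pm$, then $u=[y,a]$ for the convergent product $y=u(aua^{-1})(a^2ua^{-2})\cdots$. A continuous surjection from a $\sigma$-compact metrizable space has a Borel section. We may therefore fix Borel choices of such bounded products, and of expressions
\begin{equation}\label{comm}
g=[x_1(g),y_1(g)]\cdots[x_l(g),y_l(g)].
\end{equation}

\section{Correction on Amenable Subgroups}\label{s2}
We first correct $\hat\phi$ on a single amenable subgroup, following \cite{DOT}. We then make the corrections on $AU^+$ and $AU^-$ agree on $A$.

\subsection{Dilation}
\begin{proposition}\label{amenable}
Every closed amenable subgroup $R\le G$ admits a correction.
\end{proposition}
\begin{proof}
Let $\E$ be a left invariant mean on $L^\infty(R)$. Put $\psi(r)=\E_s\hat\phi(rs)\hat\phi(s)^*$. Then $\psi(r)$ lies over $r$ and $\psi(r)\approx\hat\phi(r)$. The formula
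\[\psi(r^{-1}r')=\E_s\hat\phi(r^{-1}s)\hat\phi(r'^{-1}s)^*\]
shows that $\psi$ is positive definite. Moreover $\psi(r)(x)=1_M$ wherever $\ell(xr)=\ell(x)$, and the measure of this set tends to $1$ as $r\to1$. So the minimal Naimark dilation $\psi(r)=V^*\rho(r)V$ is continuous, with $V$ an isometry.

The commutant $L^\infty(X)\bar\otimes M'$ acts normally on the dilation space by
\[f\cdot\rho(r)V\xi=\rho(r)V\lambda(r)^{-1}f\lambda(r)\xi.\]
This is a well defined $*$-representation because $\psi(r)$ lies over $r$. Every separable normal representation of the commutant embeds in $L^2(X,H\otimes\ell^2)$. After such an embedding, $V\in\cM$ and $\rho(r)$ lies over $r$. Put $e=\rho(1)$.

Let $V_s=\rho(s)V$ and $T=\E_sV_sV_s^*$. Then $0\le T\le e$, and $T\in\cM$ commutes with $\rho(R)$. We have
\begin{align*}
V_s^*(e-T)V_s&=\E_t\big(1_M-\psi(s^{-1}t)\psi(t^{-1}s)\big)\approx0,\\
T(e-VV^*)T&=\E_s\E_tV_s\big(\psi(s^{-1}t)-\psi(s^{-1})\psi(t)\big)V_t^*\approx0.
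\end{align*}
Let $P=1_{[1/2,1]}(T)$ and $W=PV$. Since $e-P\le2(e-T)$, the first line and \eqref{CS} give $V^*(e-P)V_r\approx0$. Hence $W^*\rho(r)W\approx\hat\phi(r)$ and $W^*W\approx1_M$. Since $P=ST=TS$ for some $S$ with $\|S\|_{op}\le2$, the second line gives $WW^*\approx P$.

Let $w$ be the polar part of $W$. Then $w\approx W$ by \eqref{polar}, and $P-ww^*\approx0$. Choose a partial isometry $j\in\cM$ with $j^*j=P-ww^*$ and range orthogonal to $1_M$. The operator $J=w^*+j$ satisfies $J^*J=P$ and $J\approx W^*$. Thus $r\mapsto J\rho(r)J^*$ is a correction.
\end{proof}

\subsection{Matching Opposite Subgroups}
\begin{proposition}\label{match}
There are corrections on $AU^+$ and $AU^-$ that agree on $A$.
\end{proposition}
\begin{proof}
Take corrections $\rho_\pm$ on $AU^\pm$ and average over $A$:
\[Z=\E_a\rho_-(a)\rho_+(a)^*\approx1_M.\]
This contraction intertwines $\rho_+|_A$ with $\rho_-|_A$, and so does its polar part $w$. By \eqref{polar}, $w\approx1_M$. The projection $w^*w$ belongs to $\cP$ and commutes with $\rho_+(A)$. By Lemma \ref{mautner}(2) it commutes with $\rho_+(U^+)$. Likewise $ww^*$ commutes with $\rho_-(AU^-)$. The required corrections are $w^*w\rho_+$ and $w^*\rho_-w$.
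\end{proof}

\section{From Root Groups to Representations}\label{s3}
In \S\ref{central} and \S\ref{mult} every simple factor of $G$ has rank at least two. We write $\rho$ for both corrections of Proposition \ref{match}, $e=\rho(1)$, and $\tilde u=\rho(u)$ for $u\in U^\pm$. Let $\cG\subseteq\cP$ be the group generated by $\tilde U^+$ and $\tilde U^-$. It is normalized by $\rho(A)$ and maps onto $G$. Let $\cK$ be the kernel.

\subsection{The Central Extension}\label{central}
For $m=m(u)=u'uu''$ with $1\ne u\in U_\alpha$, put $\tilde m=\tilde u'\tilde u\tilde u''$.

\begin{lemma}\label{weyl}
For every $\beta\in\Phi$ and $y\in U_\beta$ we have $\tilde m\tilde y\tilde m^{-1}=\widetilde{mym^{-1}}$.
\end{lemma}
\begin{proof}
Let $A_\alpha=\{a\in A:\langle\alpha,a\rangle=0\}$. Then $\rho(A_\alpha)$ commutes with $\tilde m$. If $\beta\ne\pm\alpha$, choose $a\in A_\alpha$ with $\langle\beta,a\rangle>0$. It contracts both sides, so they are equal by Lemma \ref{mautner}(1).

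It follows that the groups $\tilde U_\gamma$ with $\gamma\ne\pm\alpha$ generate $\cG$. Indeed, the component of $\alpha$ has rank at least two, so it contains a root $\gamma\ne\pm\alpha$ not orthogonal to $\alpha$. Then $s_\gamma\alpha\ne\pm\alpha$. By the case just proved, applied to $\gamma$, the groups $\tilde U_{\pm\alpha}$ are conjugate to $\tilde U_{\pm s_\gamma\alpha}$ under $\langle\tilde U_\gamma,\tilde U_{-\gamma}\rangle$.

Now let $\beta=\pm\alpha$. Choose $a\in A$ contracting $U_\beta$, and put
\[a'=mam^{-1},\qquad b=\tilde m\rho(a)\tilde m^{-1}\rho(a')^{-1}.\]
The operator $b\in\cP$ lies over $1$ and commutes with $\rho(A_\alpha)$. By Lemma \ref{mautner}(2) it commutes with every $\tilde U_\gamma$ with $\gamma\ne\pm\alpha$, hence with $\cG$. So $\rho(a')$ and $\tilde m\rho(a)\tilde m^{-1}$ induce the same automorphism of $\cG$. Therefore
\[\rho(a')^j\,\tilde m\tilde y\tilde m^{-1}\rho(a')^{-j}=\tilde m\rho(a^jya^{-j})\tilde m^{-1}\longrightarrow e.\]
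Thus $a'$ contracts both sides, and Lemma \ref{mautner}(1) applies again.
\end{proof}

\begin{proposition}\label{iscentral}
The group $\cK$ is central in $\cG$.
\end{proposition}
\begin{proof}
Let $\tilde N$ consist of the $\nu\in\cG$ whose image $n$ lies in $N$ and which satisfy $\nu\tilde y\nu^{-1}=\widetilde{nyn^{-1}}$ for all root elements $y$. This is a group, and it contains every $\tilde m$.

We claim that $\cG=\tilde U^+\tilde N\tilde U^+$. The group $\cG$ is generated by $\tilde U^+$ and the elements $\mu\in\tilde N$ inducing a simple reflection $s_\alpha$. So it suffices to show that $\mu\tilde u\nu\in\tilde U^+\tilde N\tilde U^+$ for $u\in U^+$ and $\nu\in\tilde N$. As $s_\alpha$ permutes the positive roots other than $\alpha$, we may assume $1\ne u\in U_\alpha$. If $\nu^{-1}\tilde U_\alpha\nu\subseteq\tilde U^+$, we are done. Otherwise $\nu^{-1}\tilde U_{-\alpha}\nu\subseteq\tilde U^+$, and we use $\tilde u\in\tilde U_{-\alpha}\tilde N\tilde U_{-\alpha}$ and $\mu\tilde U_{-\alpha}\mu^{-1}=\tilde U_\alpha$. This proves the claim.

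Write $k\in\cK$ as $\tilde u_1\nu\tilde u_2$. The image of $\nu$ lies in $N\cap U^+=1$. So $\nu$ centralizes all lifted root groups, and $u_2=u_1^{-1}$. Hence $k=\nu$ is central.
\end{proof}

\subsection{The Multiplier and Descent to the Lattice}\label{mult}
Let $H^2(G,\T)$ be Borel cohomology, and let $G_\infty$ be the product of the archimedean factors. By \cite{Moo,PRag},
\begin{equation}\label{H2}
H^2(G,\T)=\Hom(\pi_1(G_\infty),\T)\times(\text{a finite group}).
\end{equation}
This compact Lie group is finite if no factor is Hermitian.

In any central extension of $G$, replacing $x_i(g),y_i(g)$ in \eqref{comm} by arbitrary lifts gives a canonical section. So each class $\xi\in H^2(G,\T)$ has a canonical Borel cocycle $c_\xi$, with $c_1=1$. The maps $\xi\mapsto c_\xi(g,h)$ are continuous characters, and they separate points. By the descending chain condition, finitely many of them, given by pairs $(g_i,h_i)$, already separate points. Thus
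\[|\xi|:=\sum_i|c_\xi(g_i,h_i)-1|\]
is comparable to the distance from $\xi$ to $1$.

Let $s:G\to\cG$ be the canonical section, and put $c(g,h)=s(g)s(h)s(gh)^{-1}\in\cK$. Each $s(g)$ is a word of bounded length in $\tilde U^\pm$. Hence $s(g)\approx\hat\phi(g)$ and
\begin{equation}\label{delta}
\Delta:=\sum_i|c(g_i,h_i)-e|\approx0.
\end{equation}

Let $\cZ=L^\infty(\Omega)\subseteq e\cM e$ be the abelian von Neumann algebra generated by $\cK$. Disintegrate the representations $\rho|_{U^\pm}$ over $\Omega$. For each length, take a countable dense set of words in $U^\pm$ that are trivial in $G$. For almost every $z\in\Omega$ these act as scalars on the fibre at $z$. By continuity, so do all words that are trivial in $G$. The fibre therefore carries a Borel projective representation of $G$, with some class $\xi_z$. For all $g,h$, the function $c(g,h)\in\cZ$ is $z\mapsto c_{\xi_z}(g,h)$. In particular $\Delta(z)=|\xi_z|$.

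\begin{proposition}\label{finite}
Suppose that $\xi_z$ lies in a finite set $\Xi$ for almost every $z$. Then there is a corner representation $\pi$ of $\Gamma$ with $\sup_\gamma\|\phi(\gamma)-\pi(\gamma)\|_\phi\le C$, where $C$ depends only on $G$ and $\Xi$.
\end{proposition}
\begin{proof}
Constants may now depend on $\Xi$. Let $q\in\cZ$ be the indicator function of $\{z:\xi_z\ne1\}$. It is bounded by a constant multiple of $\Delta$, so $q\approx0$. With $e'=e-q$, the map $\sigma(g)=s(g)e'$ is a Borel representation of $G$, and $\sigma(g)\approx\hat\phi(g)$.

Choose a jointly measurable version of $\sigma(g)(x)$, and put $\kappa(x,y)=\sigma(x^{-1}y)(\Gamma x)$ for $x,y\in G$. This kernel is invariant under the diagonal action of $\Gamma$. For almost all $(x,y,y')$, the operator $\kappa(x,y)$ is a partial isometry from $e'(y)$ to $e'(x)$, and
\[\kappa(x,y)\kappa(y,y')=\kappa(x,y'),\qquad\kappa(x,y)\approx\phi(\ell(x)^{-1}\ell(y)).\]
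By Fubini's theorem there is $x_0$ with $\ell(x_0)=1$ such that these statements hold for all $x\in\Gamma x_0$ and almost all $(y,y')$. Then $\kappa(\gamma x_0,y)\kappa(\delta x_0,y)^*$ is essentially independent of $y$. Call its value $\pi(\gamma,\delta)$. We have
\[\pi(\gamma,\delta)\pi(\delta,\eta)=\pi(\gamma,\eta),\quad\pi(\gamma,\delta)^*=\pi(\delta,\gamma),\quad\pi(\eta\gamma,\eta\delta)=\pi(\gamma,\delta).\]
So $\pi(\gamma):=\pi(1,\gamma)$ is a corner representation. Finally
$\pi(\gamma)\approx\phi(\ell(y))\phi(\gamma^{-1}\ell(y))^*\approx\phi(\gamma)$.
\end{proof}

\subsection{Stability in Semifinite Algebras}
\begin{proof}[Proof of Theorem \ref{B}]
Assume (2). Then $H^2(G,\T)$ is finite, and Proposition \ref{finite} gives (1).

Assume (1). We show that $H^2_b(\Gamma,L^2(Y))=0$ for every measure preserving action of $\Gamma$ on a standard $\sigma$-finite space $Y$. Let $\omega$ be a normalized bounded $2$-cocycle with values in $L^2(Y,\R)$. The crossed product of $L^\infty(Y)$ by $\Gamma$, twisted by $\exp(i\epsilon\omega)$, is semifinite. Its canonical unitaries satisfy
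\[\phi(\gamma)\phi(\delta)=\exp(i\epsilon\omega(\gamma,\delta))\phi(\gamma\delta),\]
so their $L^2$-defect is $O(\epsilon)$. By (1) there is a corner representation $\pi=\phi+\epsilon D$, with $\|D(\gamma)\|_2$ bounded independently of $\gamma$ and $\epsilon$.

Let $b_\epsilon(\gamma)\in L^2(Y)$ be the conditional expectation of $1_MD(\gamma)\phi(\gamma)^*$. Expanding $\pi(\gamma\delta)=\pi(\gamma)\pi(\delta)$ gives, with $\omega=\omega(\gamma,\delta)$,
\[b_\epsilon(\gamma\delta)=\big(b_\epsilon(\gamma)+\gamma b_\epsilon(\delta)\big)\exp(i\epsilon\omega)+\frac{\exp(i\epsilon\omega)-1}{\epsilon}+O_{L^1}(\epsilon).\]
A weak limit point $b$ as $\epsilon\to0$ is bounded, and $i\omega(\gamma,\delta)=b(\gamma\delta)-b(\gamma)-\gamma b(\delta)$. This proves the vanishing.

If $G_1$ is a Hermitian factor, then $H^2_{cb}(G_1,\R)\ne0$. If $G_1$ has rank one, it acts properly and non-elementarily on a proper CAT$(-1)$ space, so $H^2_{cb}(G_1,L^2(G_1\times\mathbf N))\ne0$ by \cite{MS}. Inflation to $G$ and restriction to $\Gamma$ are injective \cite{Mon}. Either kind of factor therefore contradicts the vanishing.
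\end{proof}

\section{Groups with Hermitian Factors}\label{s4}
When $M=B(H)$, a non-trivial class $\xi_z$ comes from a finite-dimensional projective representation of $\Gamma$. We first show that, for non-exceptional lattices, only finitely many classes arise in this way. We then finish the proofs.

\subsection{Deligne's Property}
Let $\tilde G$ be obtained from $G$ by replacing $G_\infty$ with its universal cover. Let $\tilde\Gamma$ be the preimage of $\Gamma$, and write $\pi_1=\pi_1(G_\infty)$ additively.

\begin{definition}
The lattice $\Gamma$ has \textbf{property (D)} if there is $m\ge1$ such that $m\pi_1$ is contained in every finite index subgroup of $\tilde\Gamma$.
\end{definition}

This is a commensurability invariant. It holds for $\Gamma$ if it holds for the irreducible factors, and it is trivial without Hermitian factors. By arithmeticity \cite{Mar}, an irreducible higher rank lattice with a Hermitian factor is commensurable with an $S$-arithmetic subgroup of $\GG(k)$. Here $\GG$ is simply connected and absolutely almost simple over a number field $k$, and isotropic at the finite places of $S$.

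The next statement is Deligne's \cite{Del}; we recall the argument.

\begin{proposition}\label{csp}
If the $S$-congruence kernel of $\GG$ is central, then $\Gamma$ has (D).
\end{proposition}
\begin{proof}
Complete the preimage of $\GG(k)$ in $\tilde G$ with respect to the finite index subgroups of $\tilde\Gamma$. Call the result $E$. Let $Z$ be the closure of $\pi_1$, and let $F$ be the kernel of the map from $E$ onto the group $\GG(\mathbf A^S)$ of adelic points away from $S$. Then $Z$ is central in $E$, and by hypothesis $F/Z$ is central in $E/Z$.

The abelianization of $\GG(k)$ has finite order $a$ \cite{Mar}. So the commutator pairing $E\times F\to Z$ takes values in the $a$-torsion subgroup $Z[a]$, and $F/Z[a]$ is central in $E/Z[a]$.

A character $t$ of $Z/Z[a]$ extends to $F/Z[a]$, and thus defines a central extension of $\GG(\mathbf A^S)$ by $\T$. Over $\GG(k)$ this agrees with the extension of $G_\infty$ defined by $t|_{\pi_1}$. Their quotient lies in the kernel of $H^2(\GG(\mathbf A),\T)\to H^2(\GG(k),\T)$, which is finite by \cite[Theorem 2.7]{PR1}. Restricting to $G_\infty$ bounds the order of $t$. Hence $Z$ has finite exponent.
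\end{proof}

When some $v\in S$ has $\operatorname{rank}_{k_v}\GG\ge2$, centrality is known if $\GG$ is $k$-isotropic, and also if $\GG$ has type $B_n$ or $C_n$ ($n\ge2$), $D_n$ ($n\ge5$) or $E_7$. These results are due to Raghunathan, Kneser, Rapinchuk and Tomanov; see \cite[\S9.5]{PlR} and \cite{PR2}. The remaining types with Hermitian real forms are $A_n$, $D_4$ and $E_6$.

\subsection{Type $A$ and Rational Curves}
\begin{proposition}\label{typeA}
Let $k$ be totally real and let $\GG$ have type $A_{n-1}$, $n\ge2$. Suppose that $\GG(k_v)=SU(a_v,b_v)$ at every real place, and that $\sum_v\min(a_v,b_v)\ge2$. Then $\GG(\mathcal O_k)$ has (D).
\end{proposition}
\begin{proof}
The group $\GG$ is the special unitary group of an algebra $B$ with involution of the second kind, central simple of degree $n$ over a CM extension $K/k$. For $n=2$, tensor the quaternion algebra with any such $K$. Let $\Sigma$ be the set of non-compact places, so that $\pi_1=\Z^\Sigma$. Choose $\theta_v:K\to\C$ above each $v\in\Sigma$.

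\emph{Step 1: the moduli space.}
We use the standard PEL moduli schemes \cite[\S5]{Ko2}, \cite[\S1.4]{Lan}. For a suitable neat congruence subgroup $\Gamma$, the locally symmetric variety $Y$ of $\Gamma$ is a component of the complex fibre of such a scheme. The scheme has finite type over a ring of integers with finitely many primes inverted. It classifies abelian schemes $\cA$ with an action of an order $\mathcal O_B$, a polarization of invertible degree and a level structure. Over $\C$ one has $H_1(\cA,\Q)\cong B$.

Let $\omega_v$ be the $\theta_v$-eigenspace of the Hodge bundle. Let $\kappa_v\in H^2(\Gamma,\Z)$ be the $v$-component of the class of $\tilde\Gamma$. The line bundle $\det\omega_v$ comes from the $n$-th power of a generator of the character group of $S(U(a_v)\times U(b_v))$. With suitable signs, $c_1(\det\omega_v)=n\kappa_v$.

Choose a self-adjoint $y\in B$ with distinct real eigenvalues at all real places, such that $L=K[y]$ has Galois group $S_n$ over $K$. This is possible by weak approximation, prescribing all cycle types at some split finite places. Then $L$ is a CM field. Its unitary torus fixes a point of the symmetric space, whose abelian variety $\cA_0$ has an action of $B\otimes_KL=M_n(L)$ up to isogeny. Let $I\subset\Hom(L,\C)$ be the set of embeddings occurring in its Hodge space. It is a CM type, with $a_v$ or $b_v$ elements above $\theta_v$. Let $L'$ be the Galois closure of $L$ over $\Q$, and let $w$ be the number of roots of unity in $L'$.

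Let $t=(t_v)\in(\Q/\Z)^\Sigma$ be a character of $\pi_1$ that factors through its image in a finite quotient of $\tilde\Gamma$. We shall show that $nwt=0$, which proves (D).

\emph{Step 2: a root of a line bundle.}
Write $t_v=n_v/N$. The character $t$ extends to a homomorphism $\tilde\Gamma'\to\frac1N\Z/\Z$ for some $\Gamma'$ of finite index. So $\sum n_v\kappa_v$ vanishes modulo $N$ on the corresponding finite \'etale cover $Y'$ of $Y$. By the Kummer sequence, the pullback of
\[\mathcal L=\bigotimes_v(\det\omega_v)^{n_v}\]
to $Y'$ has an $N$-th root, defined over $\bar\Q$. The component $Y$, the cover, the root and the point $\cA_0$ all spread out over a ring of integers with finitely many primes inverted.

The projective line over $\bar{\mathbf F}_p$ is simply connected. Thus, for all large $p$, every map from it to the moduli scheme that passes through the reduction of $\cA_0$ lifts to the reduction of $Y'$. The degree of $\mathcal L$ on such a line is divisible by $N$.

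\emph{Step 3: choice of the prime.}
Fix $v\in\Sigma$. If $\min(a_v,b_v)\ge2$, put $v'=v$. Otherwise choose $v'\ne v$ in $\Sigma$. Choose four distinct embeddings of $L$:
\[i\in I,\ j\notin I\ \text{ above }\theta_v,\qquad i'\notin I,\ j'\in I\ \text{ above }\theta_{v'}.\]
Since the Galois group of $L/K$ is $S_n$, there is $\sigma\in\Gal(\bar\Q/\Q)$ with $\sigma i'=i$ and $\sigma j'=j$. When $v=v'$, we also require $\sigma i=i'$ and $\sigma j=j'$. In both cases
\begin{equation}\label{disj}
\sigma^{\pm1}\{i,\bar j\}\cap\{j,\bar i\}=\varnothing.
\end{equation}
By Chebotarev's theorem we can reduce at a place above a large prime $p$ whose Frobenius on $L'(\mu_N)$ is $\sigma$.

\emph{Step 4: a rational curve.}
The contravariant Dieudonn\'e module of the reduction of $\cA_0$ is $\D=\bigoplus_h\D_h$, indexed by the embeddings of $L$. Each $\D_h$ is a standard module for $n\times n$ matrices over the Witt vectors. Hence $F\D_h=p\D_{\sigma h}$ for $h\in I$, and $F\D_h=\D_{\sigma h}$ otherwise. The polarization pairs $\D_h$ perfectly with $\D_{\bar h}$.

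Obtain $\D^+$ from $\D$ by multiplying $\D_i,\D_{\bar j}$ by $p^{-1}$. Obtain $\D^-$ from $\D$ by multiplying $\D_j,\D_{\bar i}$ by $p$. These lattices are dual to each other. By Step 3 and \eqref{disj}, both $F$ and $V=pF^{-1}$ map $\D^+$ into $\D^-$. They therefore belong to abelian varieties $\cA^\pm$ with an isogeny $\cA^+\to\cA^-$ whose kernel $H_0$ is isomorphic to $\alpha_p^{4n}$.

The space $\D^+/\D^-$ has a $\theta_v$-part and a $\bar\theta_v$-part. They are in perfect duality, and each is a sum of two standard $\mathcal O_B$-modules. Choose an $n$-dimensional submodule of the first, together with its annihilator in the second. This gives a self-dual Dieudonn\'e lattice between $\D^-$ and $\D^+$. The choices form a projective line, and $\D$ is one of them.

Since $\D^+/\D^-$ is dual to the Frobenius twist $(\Lie H_0)^{(p)}$, the space $\Lie H_0$ has types $\theta_{v'}$ and $\bar\theta_{v'}$. In it our choices correspond to a subbundle over $\mathbf P^1$ isomorphic to $\mathcal O(-1)^n$ in each type. As the $p$-operation is zero, this subbundle is the Lie algebra of a subgroup scheme $H\subset H_0\times\mathbf P^1$. Put $\cA=(\cA^+\times\mathbf P^1)/H$.

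The $\mathcal O_B$-action and level structure pass to $\cA$. The transported polarization is a quasi-isogeny. By self-duality it is a polarization of the original degree on every fibre, and hence over the reduced base. The determinant condition holds by connectedness. We obtain a map from $\mathbf P^1$ to the moduli scheme through the reduction of $\cA_0$.

Factoring Frobenius through $\cA$ gives the exact sequence
\[0\longrightarrow(\Lie\cA^+\otimes\mathcal O)/\Lie H\longrightarrow\Lie\cA\longrightarrow(\Lie H)^{(p)}\longrightarrow0.\]
The first term has degree $n$ in each type above $v'$. The last has degree $-np$ in each type above $v$. All other degrees vanish. Thus $\deg\mathcal L=n(pn_v-n_{v'})$, and Step 2 gives
\begin{equation}\label{rel}
n(pt_v-t_{v'})=0.
\end{equation}

\emph{Step 5: varying the prime.}
We may replace $\sigma$ by $\sigma\eta$ for any $\eta\in\Gal(\bar\Q/L')$. This multiplies $p$ modulo $N$ by the cyclotomic character of $\eta$. Subtracting the two instances of \eqref{rel} shows that $\eta$ fixes $\exp(2\pi\sqrt{-1}\,nt_v)$. This root of unity therefore lies in $L'$, so $nwt_v=0$.
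\end{proof}

\subsection{Types $D_4$ and $E_6$}
\begin{proposition}\label{DE}
Let $k$ be totally real and let $\GG$ have type $D_4$ or $E_6$. If $\GG$ is compact or Hermitian at every real place, then $\GG(\mathcal O_k)$ has (D).
\end{proposition}
\begin{proof}
We find a suitable subgroup of type $A$. Let $R$ be the absolute root system, and let $R_0$ be a subsystem $4A_1$ or $3A_2$ respectively. Let $V_0$ be a non-empty finite set of finite places containing those where $\GG$ is not quasi-split. We first lift the outer Galois action to an action on $R$ such that:
\begin{itemize}
\item it preserves $R_0$ and is transitive on its components;
\item complex conjugations act by $-1$;
\item the decomposition groups at $V_0$ fix no non-zero vector.
\end{itemize}

For $E_6$, the automorphism group of $R$ is $W\times\{\pm1\}$, and the outer action is a totally odd quadratic character $\chi$. The subgroup $W(A_2)\wr\Z/3$ of $W$ contains an element $g$ of order $9$ that permutes the three components and fixes no non-zero vector. By the Grunwald--Wang theorem there is a Galois character $\vartheta$ with values in $\langle g\rangle$ that is onto on each decomposition group at $V_0$. Use $\chi\vartheta$.

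For $D_4$, the outer action is given by a totally real cubic \'etale algebra $E$. The symmetries $S_4=(\Z/2)^2\rtimes S_3$ of the extended diagram permute four orthogonal roots spanning $R_0$. Lifts $\vartheta$ of the outer action to $S_4$ are given by classes in $E^\times/E^{\times2}$ of square norm. Using elements $bN_{E/k}(b)$ and weak approximation, choose a class that is trivial at the real places and at $V_0$, and has local image $(\Z/2)^2$ at one further place split in $E$. Choose a totally odd quadratic character $\chi$ which, at each place of $V_0$, is non-trivial and different from the sign of the outer action. At these places $\chi$ does not occur in the permutation representation $\vartheta$. Again use $\chi\vartheta$.

Every lift of the outer action is realized by a maximal torus of the quasi-split inner form \cite{Gi,Rag}. A torus anisotropic over a local field transfers to every inner form over that field \cite[\S10]{Ko1}. A torus that transfers everywhere locally, and is anisotropic at a finite place, transfers globally \cite[Lemma 5.6]{LR}. So $\GG$ has a maximal $k$-torus $T$ with our Galois action.

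The root groups of $R_0$ generate a $k$-subgroup containing $T$. Its simply connected cover is $\operatorname{Res}_{k'/k}\mathbf H$, where $k'$ is totally real and $\mathbf H$ has type $A_1$ or $A_2$. Since $T$ is compact at infinity, all real forms of $\mathbf H$ are special unitary groups.

At a Hermitian place of $\GG$, the non-compact roots are those pairing non-trivially with a minuscule coweight. Its squared length is $1$ for $D_4$ and $4/3$ for $E_6$. Its projection to a component of $R_0$ is zero or minuscule, with squared length $1/2$ or $2/3$ respectively. So exactly two components are non-compact, and Proposition \ref{typeA} applies to $\mathbf H$.

The fundamental group of a compact maximal torus surjects onto that of the ambient group. Hence the fundamental group of $\mathbf H(k'\otimes\R)$ maps onto a finite index subgroup of $\pi_1$. An arithmetic subgroup of $\mathbf H$ maps into $\GG(\mathcal O_k)$. Pulling back finite index subgroups now proves (D).
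\end{proof}

\subsection{Stability on Hilbert Space}
\begin{proof}[Proof of Theorem \ref{Cthm}]
Every non-exceptional irreducible factor of $\Gamma$ has (D). Indeed, if it has a Hermitian factor and is not covered by the cases of centrality listed after Proposition \ref{csp}, then it has type $A_n$, $D_4$ or $E_6$ and all its archimedean factors are Hermitian. Propositions \ref{typeA} and \ref{DE} apply, and (D) passes from $\GG(\mathcal O_k)$ to $S$-arithmetic groups containing it.

Take $M=B(H)$ and use the notation of \S\ref{mult}. By \eqref{delta}, a spectral projection of $\Delta$ away from $0$ has finite rank at almost every $x\in X$. Every projection in $\cZ$ has constant rank, because it commutes with $s(G)$. So the part of $\cZ$ where $\xi_z\ne1$ is atomic, and each atom has a finite rank $d$. Such an atom gives a projective cocycle over $X$, with values in $U(d)$ and class $\xi_z$.

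Suppose the class of a projective $U(d)$-cocycle comes from a character $t$ of $\pi_1$. Then it lifts to a true cocycle of $\tilde G$ over $X=\tilde\Gamma\backslash\tilde G$. Mackey's imprimitivity theorem gives a $d$-dimensional unitary representation of $\tilde\Gamma$ in which $\pi_1$ acts by $t$. The group $\tilde\Gamma$ is finitely generated, since $\Gamma$ has property (T). So the image is residually finite by Malcev's theorem. Under (D) we obtain $t^m=1$.

(1) Let $m_0$ be the order of the finite group in \eqref{H2}. Apply the last paragraph to the $m_0$-th tensor power of the cocycle of an atom. We get $\xi_z^{mm_0}=1$. There are only finitely many such classes, so Proposition \ref{finite} applies.

(2) We claim that $d|\xi_z|^4\ge c_0$ for every atom with $\xi_z\ne1$, where $c_0>0$ depends only on $\Gamma$. It suffices to treat $\xi_z$ close to $1$. It is then given by a small non-zero real vector $(t_v)$, indexed by the Hermitian factors. Restrict the representation of $\tilde\Gamma$ to an irreducible factor on which this vector is non-zero. If the vector is small enough, that factor cannot have (D). It is therefore exceptional. In particular it is cocompact, and its Hermitian symmetric spaces have complex dimension at least $4$.

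Let $Y$ be the compact locally symmetric manifold of a fixed neat subgroup of $\GG(\mathcal O_k)$ in this factor. Let $\kappa_v$ now denote the invariant $2$-forms representing the classes of the universal covers of the Hermitian factors. Twist our representation by the homogeneous line bundle on the symmetric space with Chern form $\pm\sum t_v\kappa_v$, choosing the sign so that $\pi_1$ acts trivially. The result descends to a projectively flat bundle on $Y$ with Chern character $d\exp(\pm\sum t_v\kappa_v)$.

The class $4!\,\mathrm{ch}_4=d(\sum t_v\kappa_v)^4$ is integral. It is non-zero, because non-zero invariant forms are harmonic. Its norm in $H^8(Y,\R)$ is therefore bounded below. This proves the claim.

By \eqref{delta}, the Schatten $p$-defect of $\phi$ is at least a constant times $|\xi_z|d^{1/p}$, which is at least $c_0^{1/4}$ for $p\le4$. So if this defect is small, $\xi_z=1$ almost everywhere. Apply Proposition \ref{finite} with $\Xi=\{1\}$, and remove the corner as in Lemma \ref{nocorner}.
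\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A lattice in a simple group is not exceptional, so Theorem \ref{Cthm}(1) applies. Let $p_j$ be a projection of rank $j$. If the norm is not equivalent to the operator norm, then $\|p_j\|\to\infty$. The $j$-th singular value of any $v$ is at most $\|v\|/\|p_j\|$. So a map of finite defect has uniformly compact defect. In finite dimensions this holds for every map. Finally, our norms dominate the operator norm, and Lemma \ref{nocorner} applies.
\end{proof}

\section{Conclusions and Discussion}\label{s5}
Theorem \ref{A} determines the admissible norms for lattices in simple groups, and Theorem \ref{B} determines the admissible groups for semifinite algebras. The following points are not settled here.
\begin{itemize}
\item \textbf{Exceptional lattices.} For example, for cocompact irreducible lattices in $SU(2,3)\times SL_5(\R)$ we obtain only the Schatten norms with $p\le4$. The sole missing input for Theorem \ref{Cthm}(1) is property (D). By Proposition \ref{csp}, it would follow from the conjectured centrality of the congruence kernel.
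\item \textbf{Factors of rank one.} Theorem \ref{B} shows that these obstruct stability in semifinite algebras, even for irreducible lattices. The obstruction is infinite-dimensional, and does not decide stability in matrix algebras.
\item \textbf{Compact defects.} By \cite{BOT}, some compactness assumption is necessary. We do not know whether it suffices, for the operator norm, that each $\phi(\gamma)\phi(\delta)-\phi(\gamma\delta)$ be compact. Uniformity is what keeps the averaged errors in \S\ref{s2} compact.
\end{itemize}

\end{document}
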